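\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Cov}{Cov}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}

\title{\bf Hard edge universality for sums of Wishart matrices\\ with unequal and singular covariances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
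We determine the statistics of the smallest eigenvalues of a sum of arbitrarily many independent real or complex Wishart matrices, when the total number of time steps differs from the matrix size $N$ by a fixed integer. Every summand has its own covariance matrix. The covariances need not commute, their ranks may be as small as a power of $\log N$, and the underlying random variables may be discrete. From the saddle-point equation of the ensemble we extract a single number, a conductance, and prove that the Bessel statistics of the uncorrelated ensemble hold as soon as it exceeds a fixed power of $\log N$. As a condition on the conductance this is optimal up to the value of the power. In particular, random signs on the edges of any given regular bipartite expander of polylogarithmic degree form an invertible matrix with probability tending to one, and its smallest singular value obeys Edelman's law. The proof is a renormalisation of the ensemble in which half of the time steps are eliminated in each round.
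\end{abstract}

\section{Introduction}\label{sec:intro}

The smallest singular value of a large, nearly square matrix decides whether a linear system is well posed. It is also the gain of the weakest channel of a multi-antenna link, and the lowest eigenvalue of the Dirac operator in Quantum Chromodynamics~\cite{SV}. For the Wishart ensemble with independent Gaussian entries its law was found by Edelman~\cite{Edelman}. The joint statistics of all eigenvalues near the origin, the hard edge, are known as well~\cite{Forrester,RR}. Applications rest on the belief that these statistics survive in matrices with a rigid structure, provided that the structure is well enough connected, cf.~\cite{OV}.

A general way to impose structure is to divide the columns, or time steps, into $T$ epochs and to give each epoch its own covariance matrix. The result is a sum of $T$ correlated Wishart matrices. For $T=2$ Kumar~\cite{Kumar} found the joint eigenvalue density when one covariance is a multiple of the identity. Akemann, Checinski and Kieburg~\cite{ACK} computed the kernel in that case. For general covariances and general $T$ they obtained a supersymmetric generating function, and for $T=2$ they wrote down its saddle-point equations. They left the large-$N$ analysis, and with it universality, as open problems. The global density is described by such equations, see e.g.~\cite{CDS}. The local statistics cannot be universal without a hypothesis, because covariances with orthogonal ranges produce independent blocks. When $T$ grows with $N$ the ensemble also contains band matrices, lattice models and random weights on an arbitrary bipartite graph.

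Universality at the hard edge has been established for unitarily invariant ensembles~\cite{ADMN}, for Gaussian divisible matrices~\cite{BP}, for independent entries of equal variance by Tao and Vu~\cite{TV}, for complex Gaussian matrices with a single covariance~\cite{HHN}, and for sparse matrices whose support is itself random~\cite{CL}. All these models are of mean-field type. For a prescribed sparse support even the order of magnitude of the smallest singular value is a recognised difficulty, see the survey~\cite{TikICM}. The polynomial lower bounds of Rudelson and Zeitouni~\cite{RZ} and of Cook~\cite{Cook} concern dense supports. For shifted matrices with $d$ entries per row the general bounds are exponentially small in $N/d$, see~\cite{Tik} and the account in~\cite{Han1}. The circular law has recently been proved for sparse profiles~\cite{Han2,HS}, but it gives no information on an individual singular value. Bulk universality for Hermitian band matrices~\cite{YY,ER} is the closest result beyond mean field. It concerns a fixed lattice geometry and a bandwidth that is a power of $N$.

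Here we solve the hard edge problem of the $T$-epoch ensemble under a criterion that makes no reference to a geometry. We divide the spectral gap of the Hessian at the saddle point by the largest norm of the rescaled covariances. If this ratio is at least a power of $\log N$, the hard edge is universal, with a scale read off from the saddle point. The criterion allows any $T$, up to one epoch per time step. To the best of our knowledge this is the first hard edge universality theorem for prescribed supports of polylogarithmic degree. For random signs on a general expander of such degree we are not aware of an earlier proof that the matrix is invertible. The bulk of the spectrum is not treated.

Our proof uses the fact that the class of ensembles is closed under elimination. If some columns are fixed and the others are projected on their orthogonal complement, the projected columns are again independent with unequal covariances. These no longer commute, even if one starts from independent entries. We show that repeated elimination drives the ensemble to the uncorrelated one. Three ideas are borrowed. We control a graph Laplacian under random elimination by a matrix martingale, as Kyng and Sachdeva~\cite{KS} did for linear solvers. We rescale the covariances as in~\cite{GS}, and use a spectral gap to bound the rescaling, as in~\cite{KLR}. The final step, sampling a few columns and applying a central limit theorem, follows the strategy of~\cite{TV}. The conservation law behind the flow is an analogue of the observation of Gade and Wegner~\cite{GW} that the conductance of chiral models is not renormalised.

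In section~\ref{sec:problem} we define the ensemble and state the result together with examples. Section~\ref{sec:flow} contains the elimination. The hard edge statistics are deduced in section~\ref{sec:edge}, which ends with two examples on the optimality of the criterion. Open problems are collected in section~\ref{sec:outlook}. The two inequalities quoted from the literature are stated in appendix~\ref{app:ineq}, and two lemmas are proved in appendices~\ref{app:step} and~\ref{app:balance}.

\section{Formulation of the Problem}\label{sec:problem}

Fix $\F\in\{\mathbb R,\mathbb C\}$, an integer $\nu$ of either sign and a constant $K$. Put $M=N+\nu$. We consider the $N\times M$ matrix $W=(w_1,\ldots,w_M)$ and
\begin{equation}\label{Hdef}
H=WW^\dagger=\sum_{j=1}^M w_jw_j^\dagger,\qquad w_j=B_j\xi_j,\qquad \Sigma_j=\E\,w_jw_j^\dagger=B_jB_j^\dagger .
\end{equation}
The $B_j$ are deterministic matrices over $\F$ with $N$ rows. The coordinates $\xi_{j\alpha}\in\F$ of the vectors $\xi_j$ are independent and centred, have unit variance, and satisfy $\E\exp(|\xi_{j\alpha}|^2/K)\le2$. For $\F=\mathbb C$ their real and imaginary parts are independent with variance $1/2$. An epoch is a group of columns with the same covariance. In contrast to~\cite{Kumar,ACK} the epochs are shorter than $N$, as they must be for a hard edge to occur.

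Let $\lambda_1\le\lambda_2\le\ldots$ be the squares of the $\min(N,M)$ singular values of $W$. If $W$ is a standard Gaussian matrix over $\F$, then $(N\lambda_1,\ldots,N\lambda_k)$ converges in law for every $k$~\cite{RR}. We denote the limit by $(\mathfrak b_1,\ldots,\mathfrak b_k)$. For $\F=\mathbb C$ the points $4\mathfrak b_i$ form the determinantal process with the Bessel kernel of index $|\nu|$~\cite{Forrester}. For $\nu=0$ Edelman's law~\cite{Edelman} reads
\begin{equation}\label{Edelman}
\Prob(\mathfrak b_1>t)=e^{-t}\quad(\F=\mathbb C),\qquad \Prob(\mathfrak b_1>t)=e^{-t/2-\sqrt t}\quad(\F=\mathbb R).
\end{equation}

At the origin, and for $\nu=0$, the saddle-point equations of~\cite[section 4]{ACK} reduce to a scale invariant system. Its form for general $T$ and $\nu$ is
\begin{equation}\label{saddle}
q_j\Tr(\Sigma_jF)=\frac NM,\qquad F=\Big(\sum_{j=1}^Mq_j\Sigma_j\Big)^{-1},\qquad q_j>0 .
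\end{equation}
The solutions $q_j=e^{t_j}$ are the minimisers of the convex function $\log\det(\sum_je^{t_j}\Sigma_j)-\frac NM\sum_jt_j$. Given a solution we put $\Sigma_0=\one_N$, $q_0=N/(M\Tr F)$ and
\begin{equation}\label{rhodef}
\rho_j=q_jF^{1/2}\Sigma_jF^{1/2}\quad(0\le j\le M),\qquad L_{ik}=\delta_{ik}\Tr\rho_i-\Tr\rho_i\rho_k\quad(1\le i,k\le M).
\end{equation}
The matrix $L$ is the Hessian at the saddle point. Since $\sum_{j\ge1}\rho_j=\one_N$, it is also the Laplacian of a weighted graph on the time steps. We define
\begin{equation}\label{Gdef}
g=\text{second smallest eigenvalue of }L,\qquad \eps=\max_{0\le j\le M}\|\rho_j\|,\qquad \cG=\frac g\eps ,
\end{equation}
and call $\cG$ the conductance. Here $\|\cdot\|$ is the operator norm. We write $\|\cdot\|_2$ for the Hilbert--Schmidt norm and $|\cdot|$ for the Euclidean norm.

\begin{theorem}\label{thm:main}
Consider a sequence of ensembles~\eqref{Hdef} with $N\to\infty$. Suppose that eq.~\eqref{saddle} has a solution with $q_i\le Kq_j$ for all $i,j\ge1$, and that
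\begin{equation}\label{criterion}
\cG\ge(\log N)^{500}.
\end{equation}
Put $\Lambda=\Tr F\,\sum_{j=1}^Mq_j$. Then for every fixed $k$
\begin{equation}\label{mainlimit}
(\Lambda\lambda_1,\ldots,\Lambda\lambda_k)\longrightarrow(\mathfrak b_1,\ldots,\mathfrak b_k)\qquad\text{in law}.
\end{equation}
Moreover, with probability at least $1-Ce^{-c(\log N)^2}$, every unit eigenvector $y$ of $W^\dagger W$ with eigenvalue at most $(\log N)^4/\Lambda$ satisfies $\max_i|y_i|\le C\log N/\sqrt N$.
\end{theorem}

Throughout, $C$ and $c$ are positive constants depending only on $K$ and $\nu$. We have not tried to optimise the exponent in~\eqref{criterion}.

If $\sum_{j\ge1}\Sigma_j=\one_N$ and all traces are equal, then $q_j=1$ for $j\ge1$ solves eq.~\eqref{saddle}, and~\eqref{criterion} is the only hypothesis. For two epochs of lengths $N_A$ and $N_B$ one then finds $g=M\Tr\Sigma_A\Sigma_B$ and $\eps\le1/\min(N_A,N_B)$. Hence
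\begin{equation}
\cG\ge\Tr P(\one_N-P),\qquad P=N_A\Sigma_A .
\end{equation}
Thus it is enough that the two epochs share polylogarithmically many of the $N$ directions.

Next let $\nu=0$ and let $W$ have independent entries whose variances form a doubly stochastic matrix $S$, with second largest singular value $s_2$. Then $L=\one-S^TS$, $\Lambda=N^2$ and $\cG=(1-s_2^2)/\max_{ij}S_{ij}$. A special case deserves to be stated separately.

\begin{corollary}\label{cor:graph}
Take any sequence of $d$-regular bipartite graphs on $N+N$ vertices, and let $\sigma_2$ be the second largest singular value of the biadjacency matrix. Suppose that $d-\sigma_2\ge(\log N)^{500}$. Multiply the entries of this matrix by independent uniform signs, and let $s_{\min}$ be the smallest singular value of the result. Then for all $t\ge0$
\begin{equation}
\Prob\big(s_{\min}>t\sqrt d/N\big)\longrightarrow e^{-t-t^2/2}.
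\end{equation}
\end{corollary}

The same formula for $\cG$ applies to lattice models. For the even--odd block of a nearest neighbour operator on a torus of fixed dimension and even side $\mathsf L$, with independent $N_c\times N_c$ Gaussian link matrices, $\cG$ is of order $N_c/\mathsf L^2$. For a periodic band matrix of width $b$ it is of order $b^3/N^2$.

\section{Elimination of Time Steps}\label{sec:flow}

From now on $N$ is large, and
\begin{equation}
\ell=\log N,\qquad \delta=\ell^{-5}.
\end{equation}
An event holds with overwhelming probability (w.o.p.) if its probability is at least $1-Ce^{-c\ell^2}$. Polynomially many such events hold simultaneously w.o.p.

For $U\subset\{1,\ldots,M\}$ with $m=|U|$ let
\begin{equation}
V_U=\{v\in\F^N:\ v^\dagger w_j=0\text{ for all }j\notin U\}.
\end{equation}
A \emph{state} consists of $U$, the columns outside $U$, and weights $x_i>0$ for $i\in U\cup\{0\}$. We require that these columns are linearly independent, so that $n=\dim V_U=m-\nu$, and that $\sum_{j\in U}x_j\Sigma_j$ is positive definite on $V_U$. The columns inside $U$ will always be independent of the state. Choose a matrix $V$ whose columns are a basis of $V_U$ such that
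\begin{equation}\label{state}
\rho_i=x_iV^\dagger\Sigma_iV\qquad\text{satisfy}\qquad\sum_{j\in U}\rho_j=\one_n .
\end{equation}
This fixes the $\rho_i$ up to a common unitary conjugation. Put $\gamma_i=\Tr\rho_i$ and $c_{ik}=\Tr\rho_i\rho_k\ge0$, so that $\sum_{k\in U}c_{ik}=\gamma_i$. The Laplacian $L$ of the state is the matrix of the quadratic form
\begin{equation}\label{Dirichlet}
\cE(f)=\frac12\sum_{i,k\in U}c_{ik}(f_i-f_k)^2=\sum_{i\in U}\gamma_if_i^2-\Tr\Big(\sum_{i\in U}f_i\rho_i\Big)^2,\qquad f\in\mathbb R^U .
\end{equation}
Let $g$ be its second smallest eigenvalue, and put
\begin{equation}
\eps=\max_{i\in U\cup\{0\}}\|\rho_i\|,\qquad\omega=\max_{i,k\in U\cup\{0\}}\|\rho_i-\rho_k\|_2 .
\end{equation}
The state is \emph{balanced} if $\gamma_i=n/m$ for all $i\in U\cup\{0\}$. For a balanced state with large $m$ the definitions give
\begin{equation}\label{basic}
\eps\ge\frac1m,\qquad\Big\|\rho_i-\frac1m\one_n\Big\|\le\omega,\qquad\omega^2\le4\eps,\qquad g\le\frac nm\le2 .
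\end{equation}
The initial state $U=\{1,\ldots,M\}$, $x=q$ is balanced, and its parameters are those of eq.~\eqref{Gdef}. Our aim is to reach a state with $\omega\ll1/m$, in which all covariances are almost equal.

\subsection{Elimination of a single column}

Fix $j\in U$. We reveal $w_j$ and remove $j$ from $U$, keeping the weights. The vector $a=x_j^{1/2}V^\dagger w_j$ has covariance $\rho_j$. Put
\begin{equation}
J=(\one-\rho_j)^{-1},\qquad Z=a^\dagger Ja,\qquad u=Z^{-1/2}Ja .
\end{equation}
If $\|\rho_j\|<1$ and $a\ne0$, the new basis is $VP$, where the $n\times(n-1)$ matrix $P$ satisfies $P^\dagger a=0$ and $P^\dagger J^{-1}P=\one$. Since $J^{-1/2}PP^\dagger J^{-1/2}$ is the orthogonal projection on the complement of $J^{1/2}a$, we obtain
\begin{equation}\label{update}
\rho_i'=P^\dagger\rho_iP,\qquad PP^\dagger=\one+\Delta,\qquad\Delta=\rho_jJ-uu^\dagger .
\end{equation}
For Hermitian $Y$ and $Y'=P^\dagger YP$ this gives
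\begin{equation}\label{traces}
\Tr Y'=\Tr Y+\Tr\Delta Y,\qquad\Tr Y'^2=\Tr Y^2+2\Tr\Delta Y^2+\Tr(\Delta Y\Delta Y).
\end{equation}
It is convenient to apply the rule~\eqref{update} also to indices removed earlier. We therefore let $i$ range over a set $I$ with $U\cup\{0\}\subset I\subset\{0,\ldots,M\}$.

Let $\mathcal A$ be the convex cone generated by the matrices $\rho_i$ and $(\rho_i-\rho_k)^2$ with $i,k\in I$. Let $\Omega$ be the event that $Z\ge1/2$ and $a^\dagger JAJa\le\ell^2\Tr\rho_jA$ for all $A\in\mathcal A$. Outside $\Omega$ we redefine $\Delta=0$. The following lemma, proved in appendix~\ref{app:step}, says that the two terms of $\Delta$ cancel on average.

\begin{lemma}\label{lem:step}
Let $\eps$ be any number in $[1/M,2\ell^{-20}]$. Suppose that $\|\rho_i\|\le3\eps$ and $|\gamma_i-1|\le\sqrt\eps$ for all $i\in I$. Then $\Omega$ holds w.o.p. For $A\in\mathcal A$ and Hermitian $Y$ with $Y^2\le A$,
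\begin{equation}\label{stepA}
|\Tr\Delta A|+|\Tr\Delta Y^2|+|\Tr(\Delta Y\Delta Y)|\le C\ell^2\Tr\rho_jA .
\end{equation}
For every fixed Hermitian $Y$ and every $i\in I$, the expectation over $\xi_j$ satisfies
\begin{align}
\pm\E\Delta&\le C\big(|\gamma_j-1|+\eps\big)\rho_j,\label{stepB}\\
\E|\Tr(\Delta Y\Delta Y)|&\le C(\Tr\rho_jY)^2+C\eps\Tr\rho_jY^2,\label{stepC}\\
\E(\Tr\Delta\rho_i)^2&\le C\eps^2c_{ij}.\label{stepD}
\end{align}
\end{lemma}

\subsection{Elimination of half of the columns}

After many steps the state is no longer balanced. It can be moved back to the saddle point as follows, see appendix~\ref{app:balance}.

\begin{lemma}\label{lem:balance}
Multiplying the weights $x_j$, $j\in U$, by $e^{t_j}$ changes $g$ by a factor of at least $e^{-2\|t\|_\infty}$. If $|\gamma_j-n/m|\le\beta\le cg/\ell$ for all $j\in U$, then there is $t$ with $\|t\|_\infty\le C\ell\beta/g$ for which the new traces $\gamma_j$, $j\in U$, all equal $n/m$.
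\end{lemma}

We come to the central step of the proof.

\begin{proposition}\label{prop:round}
Consider a balanced state with $\eps/g\le\ell^{-20}$. Let $U'$ be a uniformly random subset of $U$ of size $\lceil m/2\rceil$, and reveal the columns in $U\setminus U'$. Then w.o.p. there are weights $x'$ for which $(U',x')$ is a balanced state, $|\log(x_i'/x_i)|\le\delta$ for $i\in U'\cup\{0\}$, and
\begin{equation}\label{flow}
\eps'\le2e^{C\delta}\eps,\qquad\frac1{g'}\le\frac{e^{C\delta}}2\Big(1+\frac1g\Big),\qquad\omega'\le e^{C((1-g)_++\delta)}\Big(\omega+\frac{C\ell^8\eps^{3/2}}g\Big).
\end{equation}
\end{proposition}

While $g$ is small it doubles, and $\eps$ at most doubles, so no conductance is lost. Once $g$ is close to one, $\omega$ stops growing.

\begin{proof}
In this proof $m,\eps,g,\omega$ refer to the given state. Put $\vartheta=\eps/g$ and $\alpha=\ell^5\eps$. Then $\alpha\le\sqrt\eps$, and $\tau=n/m$ satisfies $|\tau-1|\le C\eps$.

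\medskip\noindent\emph{Step 1: the random subset.}
The Laplacian of the given state is $L=\tau\one-\mathsf c$, where $\mathsf c=(c_{ik})$ is a Gram matrix and hence positive semi-definite. Define $\Theta=L^{-1}-\tau^{-1}$ on vectors with zero sum and $\Theta=0$ on constants. Then
\[
0\le\Theta\le\frac{\mathsf c}{\tau g},\qquad\Theta_{ii}\le\vartheta,\qquad\|\Theta\|=\frac1g-\frac1\tau .
\]
We claim that w.o.p.
\begin{equation}\label{sample}
\sum_{j\in U'}\rho_j\ge\Big(\frac12-\delta\Big)\one,\qquad\|\Theta_{U'U'}\|\le\frac12\|\Theta\|+\frac\delta g .
\end{equation}
Suppose first that each index is kept independently with probability $1/2$. Apply inequality~\eqref{Freedman} to the centred sum of the $\rho_j$, with $R=\sigma^2=\eps$. Apply it also to the centred sum of the $\Theta^{1/2}e_je_j^T\Theta^{1/2}$, with $R=\vartheta$ and $\sigma^2=\vartheta/g$. This gives~\eqref{sample}. The subset has size $\lceil m/2\rceil$ with probability at least $1/(m+1)$, and conditioning on this event proves the claim.

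\medskip\noindent\emph{Step 2: a stopping rule.}
Remove the elements of $U\setminus U'$ in uniformly random order, keeping the weights fixed and taking $I=U\cup\{0\}$. Let $U_s$ be the set left after $s$ steps, and $\cE_s$ its form~\eqref{Dirichlet}. Given the past, the next index $j$ is uniform in $U_s$, and $|U_s|\ge m/2$.

Suppose that step $s$ removes $j$. For $f\in\mathbb R^U$ let $f^j$ be obtained by replacing $f_j$ with the mean $\mu$ of the values $f_i$, $i\in U_s$, weighted by the $c_{ij}$ before the step. This choice minimises $\cE_{s-1}$ over the value at $j$. Define quadratic forms on $\mathbb R^U$ by
\[
\cZ_s(f)=\cE_s(f)-\cE_{s-1}(f^j),\qquad\cS_s=\cZ_1+\ldots+\cZ_s .
\]
Then $\cE_s(f)\le\cE_0(f)+\cS_s(f)$ for all $f$. Every function on $U_s$ has an extension to $U$ for which equality holds: assign the values $\mu$ in the reverse order of removal.

We stop at the first time $s$ at which one of the following fails:
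\begin{itemize}
\item[(a)] the event $\Omega$ has occurred in every step so far;
\item[(b)] the initial matrices satisfy $\sum_{j\in U_s}\rho_j\ge\frac13\one$;
\item[(c)] the current traces satisfy $|\gamma_i-1|\le\alpha$ for all $i\in I$;
\item[(d)] $\pm\cS_s\le\delta\cE_0$.
\end{itemize}
The current norm of $\rho_i$ is the maximum of $x_iv^\dagger\Sigma_iv/\sum_{j\in U_s}x_jv^\dagger\Sigma_jv$ over $v\in V_{U_s}\subset V_U$. By (b) it is at most $3\eps$. Hence Lemma~\ref{lem:step} applies to every step that is taken. In the martingale estimates below all increments are set to zero outside $\Omega$ and after stopping. By Lemma~\ref{lem:step} and~\eqref{sample}, w.o.p. neither (a) nor (b) fails. The next two steps show the same for (c) and (d).

\medskip\noindent\emph{Step 3: the traces.}
Let $D_s$ be the maximum of $|\gamma_i-1|$ over $I$ at time $s$. The increment of $\gamma_i$ is $\Tr\Delta\rho_i$. By~\eqref{stepA} its modulus is at most $C\ell^2\eps$. Average~\eqref{stepB} and~\eqref{stepD} over $j$ and use $\sum_jc_{ij}=\gamma_i$. The conditional mean of the increment has modulus at most $C(D_s+\eps)/m$, and its conditional second moment is at most $C\eps^2/m$. Inequality~\eqref{Freedman} gives w.o.p., up to and including the stopping time,
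\[
D_s\le C\ell^4\eps+\frac Cm\sum_{r<s}D_r .
\]
Since $s\le m$, Gronwall's inequality yields $D_s\le C\ell^4\eps<\alpha$.

\medskip\noindent\emph{Step 4: the Laplacian.}
For the step $s$ that removes $j$, put $h=f^j-\mu$, so that $h_j=0$. With the matrices before the step and sums over $U_{s-1}$, put
\[
A=\sum_ih_i^2\rho_i,\qquad Y=\sum_ih_i\rho_i,\qquad\cC_j(f)=\Tr\rho_jA=\sum_{i\ne j}c_{ij}(f_i-\mu)^2 .
\]
We have $A-Y^2=\sum_i(h_i-Y)\rho_i(h_i-Y)\ge0$. The choice of $\mu$ gives $\Tr\rho_jY=0$. The forms $\cE_s$ are unchanged when a constant is added to $f$, so eqs.~\eqref{Dirichlet} and~\eqref{traces} yield
\[
\cZ_s(f)=\Tr\Delta(A-2Y^2)-\Tr(\Delta Y\Delta Y).
\]
For fixed $j$, the bounds~\eqref{stepA}, \eqref{stepB} and~\eqref{stepC} now imply
\begin{equation}\label{Zbounds}
\pm\cZ_s\le C\ell^2\cC_j,\qquad\pm\E\cZ_s\le C\alpha\,\cC_j .
\end{equation}
The sum defining $\cC_j$ can only increase if $\mu$ is replaced by another number. Take for it the mean of $f$ over $U$, and then $f_j$. Using $c_{ij}\le C\eps$ and (d) we find
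\begin{equation}\label{Cbounds}
\cC_j\le C\vartheta\,\cE_0,\qquad\sum_{j\in U_{s-1}}\cC_j\le2\cE_{s-1}\le4\cE_0 .
\end{equation}

Represent all forms by symmetric matrices on $\mathbb R^U$ modulo constants, with $\cE_0$ as the scalar product. By~\eqref{Zbounds} we can write $\cZ_s=\cC_j^{1/2}O\,\cC_j^{1/2}$ with $\|O\|\le C\ell^2$. Therefore $\|\cZ_s\|\le C\ell^2\vartheta$ and $\cZ_s^2\le C\ell^4\vartheta\,\cC_j$. Average over $j$ and sum over the steps. The conditional second moments add up to at most $C\ell^4\vartheta$ in norm, and the conditional means to at most $C\alpha$. By~\eqref{Freedman}, w.o.p.
\[
\|\cS_s\|\le C\big(\ell^3\sqrt\vartheta+\ell^4\vartheta+\alpha\big)<\delta
\]
up to and including the stopping time. Thus w.o.p. we never stop.

\medskip\noindent\emph{Step 5: the differences.}
Fix $i,k\in I$. Let $Y=\rho_i-\rho_k$ be the current difference and $\kappa=\Tr Y^2$. Put $\chi=(1-g)_++\delta$.

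Let $f$ be a function on $U_s$ with zero sum. Property (d) and the extension of step 2 give $\cE_s(f)\ge(1-\delta)g|f|^2$. By~\eqref{Dirichlet} and (c) it follows that $\|\sum_jf_j\rho_j\|_2^2\le C\chi|f|^2$. Split an arbitrary unit vector $f$ into its mean and a part with zero sum, and use $\sum_j\rho_j=\one$ and $|\Tr Y|\le2\alpha$. Maximising $\sum_jf_j\Tr\rho_jY$ over $f$ we obtain
\[
\sum_{j\in U_s}(\Tr\rho_jY)^2\le C\chi\kappa+\frac{C\alpha^2}m\le C\chi(\kappa+\kappa_*),\qquad\kappa_*=\frac{\alpha^2}{m\delta}\le\ell^{15}\eps^3 .
\]
Let $\zeta$ be the relative increment of $\kappa+\kappa_*$ in the next step. Equation~\eqref{traces}, Lemma~\ref{lem:step} and $\sum_j\Tr\rho_jY^2=\kappa$ give, after averaging over $j$,
\[
|\zeta|\le C\ell^2\eps,\qquad\E\zeta\le C\chi/m,\qquad\E\zeta^2\le C\ell^4\eps/m .
\]
By~\eqref{Freedman} the sum of all $\zeta$ is w.o.p. at most $C\chi$. Hence $\kappa+\kappa_*$ grows by a factor of at most $e^{C\chi}$.

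\medskip\noindent\emph{Step 6: conclusion.}
Denote the parameters of the state $(U',x)$ by a tilde. By~\eqref{sample} and step 5,
\[
\tilde\eps\le2e^{C\delta}\eps,\qquad\tilde\omega\le e^{C\chi}(\omega+\ell^8\eps^{3/2}),\qquad\tilde g\ge(1-\delta)g .
\]
To improve the last bound let $h$ be supported on $U'$ with zero sum, and let $f$ be the extension of $h|_{U'}$ from step 2. The Cauchy--Schwarz inequality gives
\[
|h|^4=(h^Tf)^2\le(h^TL^{-1}h)\,\cE_0(f)\le\Big(\frac1\tau+\|\Theta_{U'U'}\|\Big)|h|^2\,\frac{\tilde\cE(h)}{1-\delta}.
\]
Together with~\eqref{sample} this shows $1/\tilde g\le\frac12e^{C\delta}(1+1/g)$.

Finally apply Lemma~\ref{lem:balance} with $\beta=2\alpha$, and then adjust $x_0$ so that $\gamma_0$ equals the other traces. Every weight changes by a factor $e^{t_i}$ with $|t_i|\le C\ell^6\vartheta\le\delta$. The matrix $\rho_i$ becomes $e^{t_i}Q^{-1/2}\rho_iQ^{-1/2}$, with $Q=\sum_{j\in U'}e^{t_j}\rho_j$. Thus the bounds on $\tilde\eps$ and $1/\tilde g$ change by factors $e^{C\delta}$. Since $\|\rho_i\|_2\le C\sqrt\eps$, we also have $\omega'\le e^{C\delta}(\tilde\omega+C\ell^6\vartheta\sqrt\eps)$. This proves~\eqref{flow}.
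\end{proof}

\subsection{The fixed point}

Iteration shows that every vector orthogonal to most of the columns has the same overlap with each of the remaining rescaled covariances.

\begin{theorem}\label{thm:fixed}
Under the hypotheses of Theorem~\ref{thm:main} there is an integer $m_*\in[\ell^{160},2\ell^{160}]$ with the following property. Let $U_*$ be a uniformly random set of $m_*$ indices, independent of $W$. W.o.p. the columns outside $U_*$ are linearly independent, and there are weights $x_i=q_i(1+O(\ell^{-4}))$, $i\in U_*\cup\{0\}$, such that
\begin{equation}\label{isotropy}
\Big|\frac{x_j}{x_0}\,v^\dagger\Sigma_jv-|v|^2\Big|\le\ell^{-70}|v|^2\qquad\text{for all }j\in U_*\text{ and }v\in V_{U_*}.
\end{equation}
Neither the event nor the weights depend on the columns inside $U_*$.
\end{theorem}

\begin{proof}
Put $m_0=M$ and $m_{r+1}=\lceil m_r/2\rceil$. Let $m_*$ be the first term not exceeding $2\ell^{160}$. It is reached in at most $2\ell$ rounds. We apply Proposition~\ref{prop:round} in each round and have to check its hypothesis. As long as this has held, the recursion~\eqref{flow} gives
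\begin{equation}\label{iter}
\eps_r\le e^{C\ell^{-4}}2^r\eps_0,\qquad\frac1{g_r}\le e^{C\ell^{-4}}\Big(1+\frac1{2^rg_0}\Big).
\end{equation}

Let $r_0$ be the first $r\ge0$ with $2^rg_0\ge1$, so that $2^{r_0}\le2/g_0$. For $r\le r_0$ we get $\eps_r/g_r\le C\ell^{-500}$ and $m_r\ge2^{-r}/\eps_0\ge\ell^{500}/2$. So the hypothesis holds in these rounds, and $\omega_{r_0}\le C\ell^{-250}$ by~\eqref{basic}.

For $r\ge r_0$, eq.~\eqref{iter} gives $g_r\ge1/3$ and $(1-g_r)_+\le2^{r_0-r}+C\ell^{-4}$. Assume inductively that $\omega_s\le\ell^{-30}$ for $r_0\le s\le r$. By~\eqref{basic} we have $\eps_s\le1/m_s+\omega_s$. Hence the hypothesis holds in round $s$, and
\[
\omega_{s+1}\le\exp\big(C2^{r_0-s}+C\ell^{-4}\big)\big(\omega_s+C\ell^8m_s^{-3/2}\big).
\]
Here the term $C\ell^8\omega_s^{3/2}\le C\ell^{-7}\omega_s$ was absorbed in the exponential. The product of the exponentials over all rounds is bounded, and $m_s^{-3/2}$ grows geometrically. Therefore
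\[
\omega_{r+1}\le C\big(\ell^{-250}+\ell^8m_r^{-3/2}\big)\le C\ell^{-232},
\]
which closes the induction.

In the last state $m_*\omega\le C\ell^{-72}$. Thus $\rho_0\ge\one/(2m_*)$ by~\eqref{basic}, and $\pm(\rho_j-\rho_0)\le2m_*\omega\,\rho_0$. In view of~\eqref{state} and $\Sigma_0=\one$ this is~\eqref{isotropy}. The logarithm of each weight has changed by at most $2\ell\delta$.
\end{proof}

\section{Solution at the Hard Edge}\label{sec:edge}

We may multiply all $q_j$ by one constant and $W$ by another without changing $\cG$ or $\Lambda\lambda_k$. We therefore assume
\begin{equation}
\sum_{j=1}^Mq_j=M,\qquad\Tr F=N,\qquad\text{so that}\qquad\Lambda=NM,\quad q_0=\frac1M,\quad\frac1K\le q_j\le K\quad(j\ge1).
\end{equation}
If $U\subset U_*$ then $V_U\subset V_{U_*}$. Hence~\eqref{isotropy} remains valid when further columns are revealed.

\subsection{Delocalisation of the singular vectors}

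\begin{lemma}\label{lem:deloc}
Let $R(\eta)=\eta(W^\dagger W+\eta)^{-1}$. W.o.p. $R(\eta)_{ii}\le C\ell^2/N$ for all $i$ and all $0<\eta\le\ell^4/\Lambda$.
\end{lemma}

\begin{proof}
By monotonicity we may take $\eta=\ell^4/\Lambda$. Fix $i$. Let $U$ be a uniformly random subset of $U_*$ of size $m=\lceil\ell^2\rceil$, and condition on $i\in U$. This event is independent of $W$ and has probability at least $1/M$, so~\eqref{isotropy} still holds w.o.p. Put $\eta'=\eta(M-1)/(m-1)\ge c\ell^2/N$ and
\[
\Psi=\min_{y:\,y_i=1}\Big(|Wy|^2+\eta'\sum_{j\in U\setminus\{i\}}|y_j|^2\Big).
\]
Each $j\ne i$ lies in $U$ with probability $(m-1)/(M-1)$. Consequently
\begin{equation}\label{Psi}
\frac\eta{R(\eta)_{ii}}=\min_{y:\,y_i=1}\big(|Wy|^2+\eta|y|^2\big)\ge\E[\Psi\,|\,W].
\end{equation}

Let $a_j$ be the orthogonal projection of $w_j$ on $V_U$, a space of dimension $n\ge m-\nu$. Minimising first over the $y_j$ with $j\notin U$ and then over the others, we find
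\[
\Psi=a_i^\dagger Aa_i,\qquad A=\Big(\one_n+\frac1{\eta'}\sum_{j\in U\setminus\{i\}}a_ja_j^\dagger\Big)^{-1}.
\]
Given the columns outside $U$, the $a_j$ are independent. By~\eqref{isotropy} their covariances lie between $c/N$ and $C/N$. Inequality~\eqref{HW} shows that w.o.p. $|a_j|^2\le Cn/N$ for all $j\in U$. Then $\Tr A^{-1}\le Cn$, and so $\Tr A\ge cn$. As $0\le A\le\one$, a second application of~\eqref{HW} gives $\Psi\ge c\ell^2/N$ w.o.p. By Markov's inequality, w.o.p. $W$ is such that this last event has conditional probability at least $1/2$. The lemma follows from~\eqref{Psi}.
\end{proof}

A unit eigenvector $y$ of $W^\dagger W$ with eigenvalue at most $\eta$ satisfies $|y_i|^2\le2R(\eta)_{ii}$. This proves the last assertion of Theorem~\ref{thm:main}.

\subsection{The reduced matrix}

We now choose a new subset $U\subset U_*$ by keeping each $j\in U_*$ independently with probability $\ell^5q_j/m_*$. Overall, $j$ lies in $U$ with probability
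\begin{equation}
p_j=\ell^5q_j/M ,
\end{equation}
and these events are pairwise negatively correlated. Thus $m=|U|$ has mean $\ell^5$ and variance at most $\ell^5$. We work on the event of Theorem~\ref{thm:fixed} and assume $\ell^5/2\le m\le2\ell^5$.

Put $\tilde w_j=(x_j/x_0)^{1/2}w_j$. Let $X$ be the matrix whose columns are the projections of $\tilde w_j$, $j\in U$, on $V_U$, written in an orthonormal basis chosen independently of these columns.

\begin{lemma}\label{lem:gauss}
With probability tending to one the columns outside $U$ are linearly independent, so that $X$ has size $(m-\nu)\times m$. Its $k$ smallest squared singular values, multiplied by $\ell^5$, converge in law to $(\mathfrak b_1,\ldots,\mathfrak b_k)$.
\end{lemma}

\begin{proof}
We first show that no single variable $\xi_{j\alpha}$ has much influence on $X$. Reveal the columns in $U_*\setminus U$ one at a time. Let $\Pi$, of rank $r$, be the orthogonal projection on the complement of the columns revealed so far, and let $a=\Pi\tilde w_j$ for the next one. By~\eqref{isotropy} and~\eqref{HW}, the event $\Omega'=\{0.9r\le|a|^2\le1.1r\}$ has probability at least $1-2e^{-cr}$. On it the rank drops by one. This proves the first assertion.

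For a fixed vector $b$ the step multiplies $|\Pi b|^4$ by $(1-\theta)^2$, where $\theta=|e^\dagger a|^2/|a|^2$ and $e=\Pi b/|\Pi b|$. Since $\E|e^\dagger a|^2=1+o(1)$ and $\E|e^\dagger a|^4\le C$,
\[
\E\,1_{\Omega'}(1-\theta)^2\le1-\frac{2-o(1)}{1.1\,r}+\frac C{r^2}\le1-\frac3{2r}.
\]
The product of these factors is at most $C(m/m_*)^{3/2}$. Apply this to the columns $b_{j\alpha}$ of $(x_j/x_0)^{1/2}B_j$ with $j\in U$. At the start, \eqref{isotropy} gives $|\Pi b_{j\alpha}|^2\le2$ and $\sum_\alpha|\Pi b_{j\alpha}|^4\le Cm_*$. On the event that all $\Omega'$ occur, the final value of $\sum_{j,\alpha}|\Pi b_{j\alpha}|^4$ therefore has expectation at most $Cm^{5/2}m_*^{-1/2}\le C\ell^{-67}$. The final value of $\sum_{j,\alpha}|\Pi b_{j\alpha}|^2$ is at most $Cm^2$. By the inequalities of Markov and Cauchy--Schwarz, with probability tending to one
\begin{equation}\label{third}
\sum_{j\in U}\sum_\alpha|\Pi b_{j\alpha}|^3\le\ell^{-28}.
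\end{equation}

Now condition on everything except the columns in $U$. Let $G$ be a standard Gaussian matrix of the size of $X$, and let $\Phi$ be $1$-Lipschitz for $\|\cdot\|_2$. The function $\Phi_s=\E\,\Phi(\,\cdot+sG)$ differs from $\Phi$ by at most $Csm$. Its third derivatives in unit directions are at most $Cs^{-2}$. Replace the $\xi_{j\alpha}$ one at a time by Gaussian variables with the same first two moments. By Taylor's formula and~\eqref{third}, $\E\Phi_s(X)$ changes by at most $Cs^{-2}\ell^{-28}$. By~\eqref{isotropy}, the resulting Gaussian matrix can be coupled to $G$ with mean distance at most $Cm\ell^{-70}$. Taking $s=m^{-2}$ we obtain
\[
|\E\Phi(X)-\E\Phi(G)|\le C\big(m^{-1}+m^4\ell^{-28}+m\ell^{-70}\big)=o(m^{-1/2}).
\]
Singular values are $1$-Lipschitz. Hence the $k$ smallest singular values of $\sqrt m\,X$ and of $\sqrt m\,G$ have the same limit law. Since $m/\ell^5\to1$ in probability, the lemma follows.
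\end{proof}

\subsection{The smallest eigenvalues}

Let $D$ be the diagonal $M\times M$ matrix with $D_{jj}=1/p_j$ for $j\in U$ and $D_{jj}=0$ otherwise. It is independent of $W$, and $\E D=\one$. We count the negative eigenvalues of $W^\dagger W-zD$, for $z\ge0$, in two ways.

Let $Y$ be defined like $X$ but with $w_j$ in place of $\tilde w_j$. With probability tending to one the block of $W^\dagger W-zD$ outside $U$ is positive definite. Its Schur complement is $Y^\dagger Y-zD_{UU}$. The number of negative eigenvalues is therefore $\#\{i:\mu_i<z\}$, where $\mu_1\le\mu_2\le\ldots$ are the eigenvalues of $D_{UU}^{-1/2}Y^\dagger YD_{UU}^{-1/2}$. The matrix $YD_{UU}^{-1/2}$ is obtained from $X$ by multiplying column $j$ by
\[
\Big(\frac{p_jx_0}{x_j}\Big)^{1/2}=\frac{\ell^{5/2}}M\big(1+O(\ell^{-4})\big).
\]
By Lemma~\ref{lem:gauss}, the numbers $\Lambda\mu_i$ converge jointly in law to the $\mathfrak b_i$, once the $\max(\nu,0)$ zeros forced by the dimensions are discarded.

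For the second count fix $A>0$, and put $\eta=A/\Lambda$, $R=R(\eta)$ and $\zeta=\|R^{1/2}(D-\one)R^{1/2}\|$. On the event of Lemma~\ref{lem:deloc}, negative correlation gives
\[
\E[\zeta^2\,|\,W]\le\sum_{i,j}\Cov(D_{ii},D_{jj})|R_{ij}|^2\le\sum_i\frac{R_{ii}^2}{p_i}\le\frac C\ell .
\]
So $\zeta\to0$ in probability. By definition $\pm\eta(D-\one)\le\zeta(W^\dagger W+\eta)$. For $0\le z\le\eta$ it follows that
\begin{equation}\label{sandwich}
(1-\zeta)W^\dagger W-(z+\zeta\eta)\ \le\ W^\dagger W-zD\ \le\ (1+\zeta)W^\dagger W-(z-\zeta\eta).
\end{equation}
Let $\hat\lambda_1\le\hat\lambda_2\le\ldots$ be the eigenvalues of $W^\dagger W$. They consist of $\max(\nu,0)$ zeros followed by the $\lambda_i$. Suppose that $\mu_i<\eta$ and $\zeta\le1/2$. Compare the numbers of negative eigenvalues in~\eqref{sandwich} at $z=\mu_i$ and as $z\downarrow\mu_i$. This yields
\[
\frac{\mu_i-\zeta\eta}{1+\zeta}\le\hat\lambda_i\le\frac{\mu_i+\zeta\eta}{1-\zeta},\qquad\text{hence}\qquad\Lambda|\hat\lambda_i-\mu_i|\le4A\zeta .
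\]
The variables $\Lambda\mu_i$ are tight and $A$ is arbitrary, so $\Lambda(\hat\lambda_i-\mu_i)\to0$ in probability. This proves~\eqref{mainlimit} and completes the proof of Theorem~\ref{thm:main}.

\subsection{Optimality of the criterion}

A logarithm in~\eqref{criterion} cannot be avoided. Take a family of regular bipartite expanders and replace each vertex by two twins, which means tensoring the biadjacency matrix with the $2\times2$ matrix of ones. The gap $g$ is unchanged. Choose the resulting degree $d$ of order $\log N$ with $d\le\frac12\log_2N$, so that $\cG$ is of order $\log N$. With random signs, each of the $N/2$ pairs of twin columns coincides with probability $2^{-d}\ge N^{-1/2}$, independently of the others. The matrix is singular with probability tending to one.

The ratio $g/\eps$ is also the right quantity at the opposite extreme, where both $g$ and $\eps$ are of order $1/N$. Take two complex Gaussian epochs of length $n$, with $N=2n$ and
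\begin{equation}
\Sigma_A=\frac1n\diag(\one_{n-1},1-\theta,\theta,0_{n-1}),\qquad\Sigma_B=\frac1n\one_N-\Sigma_A .
\end{equation}
Here $\cG=4\theta(1-\theta)$. For $\theta=0$ the matrix $W_0$ consists of two independent blocks. By~\eqref{Edelman} the limit of $N^2\lambda_1$ is then exponential with mean $2$ instead of $1$.

For $\theta>0$ we may write $W_\theta=W_0+er$, with $e=(e_n,e_{n+1})$ and $r=(\sqrt{1-\theta}-1)e^\dagger W_0+\sqrt\theta\,r'$. The two rows of $r'$ are independent of $W_0$ and have Gaussian entries of variance $1/n$ on the opposite block. A row or column of $W_0^{-1}$ has the norm of $\sqrt n$ divided by a standard Gaussian variable. By unitary invariance and independence, $\|W_0^{-1}e\|/\sqrt n$, $\|r'W_0^{-1}\|/\sqrt n$ and $\|r'W_0^{-1}e\|$ are tight. The identity
\[
W_\theta^{-1}-W_0^{-1}=-W_0^{-1}e\,(\one_2+rW_0^{-1}e)^{-1}\,rW_0^{-1}
\]
shows that $\|W_\theta^{-1}-W_0^{-1}\|/n\to0$ in probability as $\theta\to0$, uniformly in $n$. Hence~\eqref{mainlimit} fails for a small fixed $\theta>0$, although $\cG$ stays bounded away from zero.

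\section{Discussion and Outlook}\label{sec:outlook}

We have shown that a sum of Wishart matrices with unequal covariances has the hard edge of the uncorrelated ensemble whenever its conductance is polylogarithmically large. The covariances enter the limit only through the scale $\Lambda$, which is computed from the saddle point. No exact formula for the correlated ensemble is needed, so real and complex matrices and discrete entries are covered by the same argument. The mechanism is that eliminating a time step acts on the Hessian, on average, like the star--mesh transformation of an electrical network.

The criterion is sharp up to logarithms as a condition on $\cG$, but not for every individual geometry. For band matrices in one dimension it requires a width $b\ge N^{2/3}(\log N)^C$, whereas the transition is expected at $b\sim N^{1/2}$. We lose at two places: in the bound on the growth of $\eps$, and in Lemma~\ref{lem:balance}, which ignores cancellations among the errors $\gamma_j-n/m$. Replacing the spectral gap by effective resistances there is a natural next problem.

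It would also be interesting to describe the limit when $\cG$ stays bounded, and to decide whether $\cG\to\infty$ is enough for Gaussian entries. Finally, in the bulk of the spectrum the saddle point becomes complex. The positivity used in section~\ref{sec:flow} is then lost, and we do not know whether~\eqref{criterion} has an analogue that implies sine kernel statistics.

\appendix

\section{Two Concentration Inequalities}\label{app:ineq}

Let $\xi$ be one of the vectors $\xi_j$, and let $A$ be a fixed Hermitian matrix over $\F$. The Hanson--Wright inequality~\cite{RV} states that
\begin{equation}\label{HW}
\Prob\big(|\xi^\dagger A\xi-\Tr A|>t\big)\le2\exp\Big(-c\min\Big(\frac{t^2}{\|A\|_2^2},\frac t{\|A\|}\Big)\Big).
\end{equation}
In particular the $L^4$ norm of $\xi^\dagger A\xi-\Tr A$ is at most $C\|A\|_2$.

Let $X_s$ be a martingale of Hermitian $p\times p$ matrices with $X_0=0$. Suppose that its increments have norm at most $R$, and that the sum of their conditional second moments has norm at most $\sigma^2$. The matrix Freedman inequality~\cite{Tropp} bounds $\Prob(\max_s\|X_s\|\ge t)$ by $2p\exp(-t^2/(2\sigma^2+2Rt/3))$. For $p\le2N$, including the scalar case, it gives
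\begin{equation}\label{Freedman}
\max_s\|X_s\|\le\ell\sigma+\ell^2R\qquad\text{w.o.p.}
\end{equation}

\section{Moments of a Single Elimination}\label{app:step}

We prove Lemma~\ref{lem:step}. Write $a=b\xi_j$ with $bb^\dagger=\rho_j$. Since $J$ is a function of $\rho_j$,
\begin{equation}\label{Jbounds}
\rho_j\le\rho_jJ\le J\rho_jJ\le(1+C\eps)\rho_j .
\end{equation}
The matrix $b^\dagger Jb$ of the quadratic form $Z$ has trace $\gamma_j+O(\eps)$. Its norm and its squared Hilbert--Schmidt norm are at most $C\eps$. By~\eqref{HW}, $Z\ge1/2$ w.o.p. and
\begin{equation}\label{Zmom}
\E(Z-1)^4\le C\eps^2 .
\end{equation}
For $A\ge0$ the matrix $b^\dagger JAJb$ is positive semi-definite with trace at most $2\Tr\rho_jA$. Applying~\eqref{HW} to the $O(M^2)$ generators of $\mathcal A$ shows that $\Omega$ holds w.o.p.

On $\Omega$ we have $|u|^2\le\|J\|\le2$, so both $\pm\Delta$ and $\Delta^2$ are at most $C(\rho_j+uu^\dagger)$. Moreover $u^\dagger Au\le2\ell^2\Tr\rho_jA$ for $A\in\mathcal A$, and $|\Tr(\Delta Y\Delta Y)|\le\Tr\Delta^2Y^2$. This proves~\eqref{stepA}.

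For~\eqref{stepB} fix a vector $e$, and put $\sigma=e^\dagger\rho_je$ and $Q=|e^\dagger Ja|^2$. Both $e^\dagger\rho_jJe$ and $\E Q$ equal $(1+O(\eps))\sigma$, and $Q$ has $L^4$ norm at most $C\sigma$. The covariance of two quadratic forms $\xi^\dagger A\xi$ and $\xi^\dagger A'\xi$ is a combination of $\Tr AA'$ and of the products $A_{\alpha\alpha}A'_{\alpha\alpha}$ with bounded coefficients. For $A\ge0$ its modulus is thus at most $C\|A'\|\Tr A$. Hence $|\Cov(Q,Z)|\le C\eps\sigma$. Now write
\[
\frac QZ=Q-Q(Z-1)+\frac{Q(Z-1)^2}Z .
\]
The second term has expectation $O(|\gamma_j-1|+\eps)\sigma$. The third term contributes $O(\eps)\sigma$ on $\Omega$, by~\eqref{Zmom}. Restricting the other terms to $\Omega$ costs at most $C\sigma\Prob(\Omega^c)^{1/2}\le C\eps\sigma$. Since $e^\dagger\Delta e=1_\Omega(e^\dagger\rho_jJe-Q/Z)$, we obtain~\eqref{stepB}.

Next let $Y$ be Hermitian and put $Q=a^\dagger JYJa$. From~\eqref{Jbounds} and the Cauchy--Schwarz inequality,
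\begin{equation}\label{Qmom}
|\E Q-\Tr\rho_jY|^2\le C\eps^2\Tr\rho_jY^2,\qquad\operatorname{Var}Q\le C\|b^\dagger JYJb\|_2^2\le C\eps\Tr\rho_jY^2 .
\end{equation}
Expanding $\Delta$, we have on $\Omega$
\[
|\Tr(\Delta Y\Delta Y)|\le4Q^2+C\eps|YJa|^2+C\eps\Tr\rho_jY^2 .
\]
Taking expectations gives~\eqref{stepC}.

Finally take $Y=\rho_i$ and put $c'=\Tr\rho_jJ\rho_i$. On $\Omega$,
\[
Z\Tr\Delta\rho_i=c'(Z-1)+(c'-\E Q)-(Q-\E Q).
\]
We have $c'\le2c_{ij}\le C\eps$ and $|c'-\E Q|\le C\eps c_{ij}$ by~\eqref{Jbounds}, and $\Tr\rho_j\rho_i^2\le3\eps c_{ij}$. By~\eqref{Zmom} and~\eqref{Qmom} each of the three terms has second moment at most $C\eps^2c_{ij}$. This proves~\eqref{stepD}.

\section{Restoration of the Saddle Point}\label{app:balance}

We prove Lemma~\ref{lem:balance}. All sums run over $U$. Put $Q_t=\sum_ie^{t_i}\rho_i$. The state with the new weights has the matrices $e^{t_i}Q_t^{-1/2}\rho_iQ_t^{-1/2}$. Denote its traces, form and Laplacian by $\gamma(t)$, $\cE_t$ and $L(t)$. Completing the square in $Q_t^{1/2}OQ_t^{-1/2}$ shows that
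\[
\cE_t(f)=\min_O\sum_ie^{t_i}\Tr\big[\rho_i(f_i-O)Q_t^{-1}(f_i-O)^\dagger\big],
\]
where $O$ runs over all $n\times n$ matrices. Both $e^{t_i}$ and $Q_t^{-1}$ are at least $e^{-\|t\|_\infty}$. Hence $\cE_t\ge e^{-2\|t\|_\infty}\cE_0$, which is the first assertion.

The operators $e^{-sL(t)}$, $s\ge0$, form a Markov semigroup. For $\|t\|_\infty\le1$ and a vector $r$ with zero sum it follows that
\begin{equation}\label{green}
\|L(t)^{-1}r\|_\infty\le\|r\|_\infty\int_0^\infty\min\big(1,\sqrt m\,e^{-cgs}\big)\,ds\le\frac{C\ell}g\|r\|_\infty .
\end{equation}
Differentiating $\gamma_i(t)=e^{t_i}\Tr\rho_iQ_t^{-1}$ gives $\partial\gamma_i/\partial t_k=L(t)_{ik}$. Take $r_i=n/m-\gamma_i(0)$, which has zero sum, and solve
\[
\frac{dt}{ds}=L(t)^{-1}r,\qquad t(0)=0 .
\]
If $\beta\le cg/\ell$, then by~\eqref{green} the solution exists for $0\le s\le1$ and satisfies $\|t\|_\infty\le C\ell\beta/g<1$. Along it $\gamma(t(s))=\gamma(0)+sr$. At $s=1$ all traces equal $n/m$.

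\end{document}
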